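# Rigidity of free Bogoljubov crossed products and of the cores of free Araki–Woods factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the free Bogoljubov crossed products $\Gamma(H_{\mathbb R})''\rtimes\mathbb Z$ and the continuous cores of free Araki–Woods factors that come from mixing orthogonal representations. We first prove that, for a generic mixing representation, every embedding of such a factor into an amplification of another one respects the canonical abelian subalgebras up to inner conjugacy. Next, we deduce that the semifinite factor alone remembers a generic mixing representation among all orthogonal representations, and we determine when the factors of two subrepresentations embed into each other. This yields a continuum of pairwise non-embeddable strongly solid $\mathrm{II}_1$ factors with the Haagerup property and trivial fundamental group. Finally, we prove that every solid von Neumann algebra with separable predual is $\omega$-solid, which answers a question of Houdayer and Raum.

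## 1. Introduction and statement of the main results

Voiculescu's free Gaussian functor and its non-tracial version, due to Shlyakhtenko [Sh97], attach a semifinite von Neumann algebra $M(U)$ to every orthogonal representation $U:G\to\mathcal O(H_{\mathbb R})$ of $G=\mathbb Z$ or $G=\mathbb R$. For $G=\mathbb Z$, it is the *free Bogoljubov crossed product* $\Gamma(H_{\mathbb R})''\rtimes\mathbb Z$. For $G=\mathbb R$, it is the *continuous core* of the free Araki–Woods factor $\Gamma(H_{\mathbb R},U_t)''$. In both cases it contains a canonical abelian subalgebra $\mathrm L(G)$.

When $U$ is mixing, $M(U)$ closely resembles a free group factor. For $G=\mathbb Z$, it is strongly solid and has the Haagerup property and the complete metric approximation property [HS11]. Parallel results for cores were obtained in [Ho10, HRi11], and Houdayer and Raum showed that these cores are $\omega$-solid [HR15].

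Much less is known about classification, a problem that goes back to a question of Shlyakhtenko recorded in [Ra14]. The rigidity theorems of Raum [Ra14], like the type III results of Houdayer, Shlyakhtenko and Vaes [HSV19] and of Isono [Is26], locate $\mathrm L(G)$ through its non-amenable relative commutant. They therefore need an almost periodic part. For mixing representations, free entropy detects singularity with respect to Lebesgue measure [Sh04, HS11, Ha18], but it does not compare two singular measures. In the other direction, a core may carry several trace-scaling flows [CN26], and the free group factors were recently shown to be mutually isomorphic [OAI26].

The aim of this paper is to show that a typical mixing representation nevertheless gives a very rigid factor. We need some terminology.

Put $M^\infty=M\,\overline\otimes\,\mathcal B(\ell^2)$. A *stable embedding* of a semifinite factor $N$ into a semifinite factor $M$ is a normal injective $*$-homomorphism $N\to M^\infty$, possibly non-unital, that sends finite projections to finite projections.

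Identify $\widehat G$ with $\mathbb R/2\pi\mathbb Z$ or $\mathbb R$, and write $|u|$ for the distance from $u\in\widehat G$ to $0$. A nonzero representation with spectral measure $\mu$ is *lacunary* if there are positive numbers $r_n,R_n\to0$ with $r_n/R_n\to0$, and finite $3R_n$-separated sets $S_n=-S_n\subset\widehat G$, such that
$$\mu\{\gamma:\operatorname{dist}(\gamma,S_n)>r_n\}\to0\quad\text{and}\quad\sup_{|u|\ge2R_n}\mu\{\gamma:\operatorname{dist}(\gamma+u,S_n)\le R_n\}\to0 .$$
This depends only on the measure class of $\mu$.

**Theorem A.** *Let $G,G'\in\{\mathbb Z,\mathbb R\}$. Let $U$ be any mixing orthogonal representation of $G$ that has a lacunary subrepresentation. Let $V$ be any orthogonal representation of $G'$ such that $M(V)$ is a factor, and let $\theta:M(U)\to M(V)^\infty$ be any stable embedding. Assume that $V$ is mixing, or that $\theta$ maps onto a corner. Then there is a partial isometry $v\in M(V)^\infty$ with $v^*v=\theta(1)$ and*
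$$v\,\theta(\mathrm L(G))\,v^*\subset\mathrm L(G')\,\overline\otimes\,\ell^\infty .$$

No compatibility of $\theta$ with the dual actions is assumed. Some hypothesis on $U$ is necessary, since the regular representation of $\mathbb Z$ gives $\mathrm L(\mathbb F_2)$.

The proof, given in Section 3, uses Popa's malleable deformation [Po06b] and an estimate in the spirit of his asymptotic orthogonality and spectral gap arguments [Po83, Po08]. The source of rigidity is different, because $\mathrm L(G)$ is maximal abelian and has no relative property (T). Lacunarity provides bounded Fourier multipliers that almost annihilate the orbit of a generator but detect every small perturbation of $\mathrm L(G)$. As a result, the amount by which the deformation moves $\mathrm L(G)$ cannot take small positive values, and a continuity argument forces it to vanish in the limit.

Denote by $\mathcal P$ the set of probability measures on $[0,1]$ whose Fourier transform vanishes at infinity. It is a Polish space for the distance $\|\widehat\mu-\widehat\nu\|_\infty$. Given $\mu\in\mathcal P$ and a Borel set $E$ with $\mu(E)>0$, let $U_E$ be the mixing representation of $G$ on the real Hilbert space underlying $\mathrm L^2(E,\mu)$, where $t$ acts as multiplication by $e^{it\gamma}$.

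**Theorem B.** *Every $\mu$ in a dense $G_\delta$ subset of $\mathcal P$ has the following properties, for $G\in\{\mathbb Z,\mathbb R\}$ and all Borel sets $E,F$ of positive measure.*

1. *If $V$ is any orthogonal representation of $G$ with $M(V)^\infty\cong M(U_E)^\infty$, then $V\cong U_E$. For $G=\mathbb Z$, the fundamental group of $M(U_E)$ is trivial.*
2. *There is a stable embedding of $M(U_E)$ into $M(U_F)$ if and only if $\mu(E\setminus F)=0$.*

Sets of measure $1/2$ thus give a continuum of strongly solid $\mathrm{II}_1$ factors, none of which embeds into an amplification of another. Popa and Vaes [PV22] obtained embedding theorems of this kind for Bernoulli crossed products by non-amenable groups.

For $G=\mathbb R$, part (1) says that the free Araki–Woods factor of $U_E$ is determined by its core among all free Araki–Woods factors. An inclusion with expectation induces a trace preserving inclusion of cores. So by part (2), the free Araki–Woods factor of $U_E$ embeds with expectation into that of $U_F$ exactly when $\mu(E\setminus F)=0$. We do not classify the factors of all mixing representations. Theorem B is proved in Section 4.

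Our last result concerns the two notions of solidity compared in [HR15]. Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. A diffuse von Neumann algebra $M$ is *solid*, respectively *$\omega$-solid*, if every subalgebra $Q\subset M$ with expectation such that $Q'\cap M$, respectively $Q'\cap M^\omega$, is diffuse, is amenable. Houdayer and Raum observed that the proof of [Oz04, Proposition 7] covers only property Gamma, and they left open whether the two notions coincide.

**Theorem C.** *Any solid von Neumann algebra with separable predual is $\omega$-solid.*

The proof, in Section 5, is independent of the other sections. Rather than perturbing generators of $Q$, it moves all of $Q$ by an infinite product of unitaries, as in the classical proof of McDuff's theorem.

## 2. Preliminaries

All representations act on separable Hilbert spaces. An $N$-bimodule is *weakly coarse* if the associated representation of $N\otimes_{\rm alg}N^{\rm op}$ is continuous for the minimal tensor norm.

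### 2.1. The crossed products

Let $H$ be the complexification of $H_{\mathbb R}$. Write $H_I$ for the spectral subspace of $I\subset\widehat G$, and $H_0$ for the space of vectors with compact spectral support. There is a canonical antilinear involution $\xi\mapsto\overline\xi$ on $H_0$. It is complex conjugation for $G=\mathbb Z$ and the Tomita involution for $G=\mathbb R$. It commutes with $U$ and maps $H_I$ boundedly onto $H_{-I}$ when $I$ is relatively compact.

Let $P$ be the von Neumann algebra generated on the full Fock space $\mathcal F(H)$ by the operators
$$W(\xi)=\ell(\xi)+\ell(\overline\xi)^*,\qquad\xi\in H_0 .$$
Then $M(U)=P\rtimes G$, with $\lambda_tW(\xi)\lambda_t^*=W(U_t\xi)$.

Identify $B=\mathrm L(G)$ with $\mathrm L^\infty(\widehat G)$ so that $\lambda_t(x)=e^{itx}$. The trace satisfies $\operatorname{Tr}=\operatorname{Tr}\circ\mathrm E_B$. On $B$ it is the Haar probability measure for $G=\mathbb Z$ and $e^{-x}dx$ for $G=\mathbb R$. We have $\mathrm L^2(M(U))=\mathcal F(H)\otimes\mathrm L^2(B)$, where $P$ acts on the first leg and $\lambda_t$ acts diagonally.

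Let $\nu_U$ and $n_U$ be the spectral measure and the multiplicity function of $\bigoplus_{k\ge1}U^{\otimes k}$. For a measure $\sigma$ on $\widehat G$, let $[\sigma]$ be the class of the image of $dx\,d\sigma(\gamma)$ under $(x,\gamma)\mapsto(x+\gamma,x)$. Then the $B$-bimodule $\mathrm L^2(M(U))\ominus\mathrm L^2(B)$ has measure class $[\nu_U]$ and multiplicity $n_U(\gamma)$; see [NS02] and [Ra14, Section 2.4].

If $U\ne0$ is weakly mixing, then $M(U)$ is a type II factor and $\nu_U$ has no atoms, so every graph is $[\nu_U]$-null. Hence $B$ is maximal abelian. It is also *singular*: a partial isometry $v$ with $v^*v,vv^*\in B$ and $vBv^*=Bvv^*$ belongs to $B$.

### 2.2. Two lemmas from harmonic analysis

A finite measure on $\widehat G$ is *Rajchman* if its Fourier transform vanishes at infinity. If $U$ is mixing, then $\nu_U$ is Rajchman.

**Lemma 2.1.** *Let $\sigma$ be a Rajchman measure, and let $\Delta,\Delta'$ be Borel maps from Borel subsets of $\widehat G$ to a standard Borel space. If all level sets of $\Delta'$ are null, then $\{(x,\gamma):\Delta(x+\gamma)=\Delta'(x)\}$ is null for $dx\,d\sigma(\gamma)$.*

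*Proof.* We may assume that both domains have finite measure. Partition the target into finitely many Borel sets whose preimages $X_i'$ under $\Delta'$ have measure at most $\varepsilon$. Let $X_i$ be their preimages under $\Delta$. The set in question has measure at most
$$\sum_i\iint1_{X_i}(x+\gamma)1_{X_i'}(x)\,dx\,d\sigma(\gamma).$$
Apply Parseval's formula and split the frequencies at $L\ge1$. The sum is at most a fixed multiple of $L\varepsilon+\sup_{|t|>L}|\widehat\sigma(t)|$. Let $\varepsilon\to0$ and then $L\to\infty$. ∎

For an integer $T\ge2$, let $\mathbb E_t$ denote the average over $t\in G\cap[0,T)$, and put
$$m_T(u)=\mathbb E_t\,e^{itu},\qquad\chi_T=1-m_T^2,\qquad\langle u\rangle_T=\min(1,T^2|u|^2).$$
Then $|m_T(u)|\le\pi/(T|u|)$. Both $1-|m_T(u)|^2$ and $1-\operatorname{Re}m_T(u)$ are comparable to $\langle u\rangle_T$, with absolute constants.

**Lemma 2.2.** *Let $\mu$ be the spectral measure of a lacunary representation. There are integers $T_n\to\infty$ and real finite measures on $G\cap[0,2T_n]$ whose Fourier transforms $\phi_n$ satisfy $\|\phi_n\|_\infty\le3$ and*
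$$\sup_{u\in\widehat G}\int|\phi_n(\gamma+u)-\chi_{T_n}(u)|^2\,d\mu'(\gamma)\to0$$
*for every finite measure $\mu'\prec\mu$.*

*Proof.* Choose $T_n$ with $r_nT_n\to0$ and $R_nT_n\to\infty$, and put
$$\phi_n(\gamma)=1-\sum_{a\in S_n}m_{T_n}(\gamma-a)^2 .$$
The corresponding measure is real because $S_n=-S_n$. The terms with $|\gamma-a|\ge R_n/2$ contribute $O((R_nT_n)^{-2})$ in total, and there is at most one other term. So $\|\phi_n\|_\infty\le3$ for large $n$.

Let $|\gamma-a|\le r_n$ with $a\in S_n$. If $|u|\le2R_n$, then
$$\phi_n(\gamma+u)=1-m_{T_n}(\gamma-a+u)^2+o(1)=\chi_{T_n}(u)+o(1).$$
If $|u|\ge2R_n$ and $\operatorname{dist}(\gamma+u,S_n)>R_n$, then both $\phi_n(\gamma+u)$ and $\chi_{T_n}(u)$ equal $1+o(1)$. All errors are uniform. By lacunarity, the remaining $\gamma$ have $\mu'$-measure $o(1)$, uniformly in $u$. ∎

### 2.3. Ultraproducts

The next proposition follows Ozawa's argument in [Oz10].

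**Proposition 2.3.** *Let $U$ be mixing, let $p\in M(U)^\infty$ be a projection of finite trace and put $N=pM(U)^\infty p$. Then $\mathrm L^2(N^\omega)\ominus\mathrm L^2(N)$ is weakly coarse.*

*Proof.* Put $M=M(U)$, and let $J$ be the canonical conjugation on $\mathrm L^2(M)$. Let $\mathcal T$ be the C\*-algebra generated by $C_0(\widehat G)$ and $\ell(H)C_0(\widehat G)$. It is a quotient of $C^*(\ell(H))\rtimes G$, so it is nuclear. Its subalgebra $\mathcal A$ generated by $C_0(\widehat G)$ and $W(H_0)C_0(\widehat G)$ is exact and weakly dense in $M$.

The space $\mathrm L^2(M)$ is the full Fock space of the $B$-bimodule $H\otimes\mathrm L^2(B)$, and $J$ exchanges left and right creation operators [Sh99]. Up to signs and adjoints, the only nonzero commutators between generators of $\mathcal T$ and of $J\mathcal TJ$ are therefore supported on $\mathrm L^2(B)$, where they have the form
$$b\mapsto a\,\mathrm E_B(W(\xi)^*\,a'b\,W(\eta)),\qquad a,a'\in C_c(\widehat G),\quad\xi,\eta\in H_0 .$$
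This is convolution by a Rajchman measure, cut off on both sides, and so it is compact. Hence $[\mathcal T,J\mathcal TJ]$ consists of compact operators. The same holds on $\mathcal H=\mathrm L^2(M^\infty)$ once $\mathcal T$ and $\mathcal A$ are tensored with $\mathcal K(\ell^2)$.

Compact operators vanish on $\mathcal H^\omega\ominus\mathcal H$. By nuclearity, the representation of $\mathcal A\otimes_{\rm alg}\mathcal A^{\rm op}$ on this space is min-continuous. Consider the closed subspace spanned by bounded, weakly null sequences lying in a finite corner of $M^\infty$. It is a normal $M^\infty$-bimodule.

Exact C\*-algebras have property C, that is, $\mathcal A^{**}\otimes_{\rm alg}\mathcal D^{**}\to(\mathcal A\otimes_{\min}\mathcal D)^{**}$ is min-continuous for every $\mathcal D$ [BO08, Theorem 9.3.1]. So this bimodule is weakly coarse. It remains to cut it down by $p$. ∎

### 2.4. Intertwining and the malleable deformation

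Put $M=M(V)$ and $A=\mathrm L(G')$, and regard $A$ as $A\otimes e_{11}\subset M^\infty$. Let $Q\subset qM^\infty q$ with $\operatorname{Tr}(q)<\infty$. By Popa's theorem [Po06a, Po06b], in the form of [HSV19, Theorem 2.2], the following are equivalent.

- There are projections $e\in Q$ and $f\in A$ with $\operatorname{Tr}(f)<\infty$, a unital normal homomorphism $\vartheta:eQe\to Af$ and a nonzero partial isometry $v\in eM^\infty f$ such that $xv=v\vartheta(x)$ for all $x\in eQe$.
- There is no net $u_i\in\mathcal U(Q)$ with $\|\mathrm E_A(x^*u_iy)\|_2\to0$ for all $x,y\in qM^\infty e_{11}$.

We then write $Q\preceq A$. If $Q\not\preceq A$, such a net shows that $q\mathrm L^2(M^\infty)\otimes_A\mathcal L$ has no nonzero $Q$-central vector, for any $A$-$Q$-bimodule $\mathcal L$.

Put $\widetilde M=M(V\oplus V)=M*_AM$. The rotation by the angle $\pi s/2$ and the reflection $1\oplus(-1)$ induce trace preserving automorphisms $\alpha_s$ and $\beta$ of $\widetilde M$. They fix $A$, and they satisfy $\beta|_M=\mathrm{id}$ and $\beta\alpha_s=\alpha_{-s}\beta$. We use two standard facts [HS11, HRi11].

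- On $\mathrm L^2(M)$, the map $\mathrm E_M\circ\alpha_s$ multiplies the $k$-th Fock level by $\cos(\pi s/2)^k$. It is thus a positive operator for $0\le s\le1$.
- The $M$-bimodule $\mathrm L^2(\widetilde M)\ominus\mathrm L^2(M)$ and the $M$-$\alpha_1(M)$-bimodule $\mathrm L^2(\widetilde M)$ both have the form $\mathrm L^2(M)\otimes_A\mathcal L$. The first is weakly coarse, since $A$ is amenable.

Both facts pass to $M^\infty\subset\widetilde M^\infty$. We recall Popa's doubling argument; compare [HRi11, Theorem 4.3].

**Lemma 2.4.** *Let $q\in M^\infty$ be a nonzero projection of finite trace. If $\alpha_s\to\mathrm{id}$ uniformly in $\|\cdot\|_2$ on a group $\mathcal G\subset\mathcal U(qM^\infty q)$, then $\mathcal G''\preceq A$.*

*Proof.* Put $Q=\mathcal G''$ and assume that $Q\not\preceq A$. For small $s=2^{-n}$, the element $v$ of minimal $\|\cdot\|_2$ in the closed convex hull of $\{u^*\alpha_s(u):u\in\mathcal G\}$ is nonzero. It satisfies $xv=v\alpha_s(x)$ for all $x\in Q$.

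Since $vv^*$ commutes with $Q$, it lies in $M^\infty$ and is fixed by $\beta$. Hence $\alpha_s(\beta(v)^*v)$ is nonzero, and it satisfies the same relation with $2s$ in place of $s$. Iterating, we reach $s=1$. This gives a nonzero $Q$-central vector in a bimodule that has none. ∎

## 3. Proof of Theorem A

### 3.1. Uniform convergence on the canonical subalgebra

Let $U$ be as in Theorem A. Fix a unit vector $\xi=\overline\xi\in H_0$ in a lacunary subrepresentation. If $G=\mathbb Z$, put $e=1$. If $G=\mathbb R$, put $e=1_{[-L,L]}\in\mathrm L(G)$, where $[-L,L]$ is any interval containing the spectral support of $\xi$. In this subsection, $B$ stands for $\mathrm L(G)e$ and $\lambda_t$ for $\lambda_te$.

**Theorem 3.1.** *Let $eM(U)e\subset N\subset\widetilde N$ be unital inclusions of tracial von Neumann algebras with separable preduals. Assume that the $N$-bimodule $\mathrm L^2(\widetilde N^\omega)\ominus\mathrm L^2(N)$ is weakly coarse. Let $\alpha_s:N\to\widetilde N$, $0\le s\le1$, be a pointwise $\|\cdot\|_2$-continuous path of trace preserving embeddings with $\alpha_0=\mathrm{id}$. Assume that each $\mathrm E_N\circ\alpha_s$ is a positive operator on $\mathrm L^2(N)$. Then*
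$$\lim_{s\to0}\ \sup_{t\in G}\|\alpha_s(\lambda_t)-\lambda_t\|_2=0 .$$

*Proof.* Put $\mathcal C=B'\cap N$ and $\mathcal Z=\mathcal C'\cap N$. Since $B\subset\mathcal C$, the algebra $\mathcal Z$ is the centre of $\mathcal C$. Let $\mathrm E:\widetilde N^\omega\to N$ be the trace preserving expectation.

**Step 1: Splitting a generator.** Put $y=eW(\xi)e=y^*$. The spectral measure class of $\xi$ is symmetric, so $\mathrm E_B(y^2)$ has support $e$. The range projection of $ByB$ lies in $B'\cap eM(U)e=B$, and hence equals $e$. Therefore
$$a\in\mathcal C\text{ and }ay=0\quad\Longrightarrow\quad a=0.\tag{3.1}$$

For $k\ge1$, write $\xi=\xi_1+\dots+\xi_k$, where the $\xi_j$ lie in disjoint spectral subspaces and $\|\xi_j\|^2=1/k$. The vectors $\overline\xi_j$ are also orthogonal, with norms $O(k^{-1/2})$. Here and below, implied constants depend only on $\xi$. Put
$$y_j=eW(\xi_j)e,\qquad y_{j,t}=\lambda_ty_j\lambda_t^*=eW(U_t\xi_j)e .$$
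For $a,b\in\mathcal C$, the elements $ay_jb$ have mutually singular spectral measures for $\operatorname{Ad}\lambda_t$. Hence
$$\sum_j\|ay_jb\|_2^2=\|ayb\|_2^2.\tag{3.2}$$
For the same reason, an element of $\mathcal C$ that commutes with $y$ commutes with every $y_j$.

For orthogonal vectors $\eta_j$, we have $\|\sum_j\ell(\eta_j)\otimes x_j\|^2\le\sum_j\|\eta_j\|^2\|x_j\|^2$. Thus $\|\sum_jy_j^*\otimes y_j^{\rm op}\|_{\min}=O(k^{-1/2})$. Weak coarseness gives, for all $a,b\in\widetilde N^\omega$,
$$\sum_j\langle ay_j,y_jb\rangle=\sum_j\langle\mathrm E(a)y_j,y_j\mathrm E(b)\rangle+O(k^{-1/2})\|a\|_2\|b\|_2.\tag{3.3}$$

It follows that $\mathcal C_0=\mathcal C\cap\{y\}'$ is atomic. Indeed, if $\mathcal C_0q$ were a diffuse summand, we could take for $a=b$ a weakly null sequence of its unitaries. Then (3.2) and (3.3) give $\|qy\|_2^2=O(k^{-1/2})$ for all $k$, contradicting (3.1).

**Step 2: Measuring the deformation.** For fixed $s$, put
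$$w_t=\alpha_s(\lambda_t)\lambda_t^*,\qquad d_t=\alpha_s(\lambda_t)-\lambda_t,\qquad c_t=\mathrm E_{\mathcal Z}(w_t).$$
Since $w_{t'}^*w_t=\lambda_{t'}w_{t-t'}\lambda_{t'}^*$, we have $\mathrm E_{\mathcal Z}(w_{t'}^*w_t)=c_{t-t'}$. By Bochner's theorem, $c_t=\int e^{itu}\,dK(u)$, where $K$ is a measurable field of probability measures on $\widehat G$ over the spectrum of $\mathcal Z$.

If $\phi$ is the Fourier transform of a finite measure $\sigma$ on $G$, write $(\phi\star v)_t=\int v_{t+t'}\,d\sigma(t')$. For an integer $T\ge2$, define
$$h_t=(\chi_T\star w)_t,\qquad\operatorname{Var}_t=\mathrm E_{\mathcal Z}(h_t^*h_t)-|\mathrm E_{\mathcal Z}(h_t)|^2,$$
$$z(s,T)=\mathbb E_t(1-|c_t|^2)=\iint\bigl(1-\operatorname{Re}m_T(u-u')\bigr)\,dK(u)\,dK(u').$$
Note that $\|h_t\|_\infty\le2$. There is an absolute constant $C_0$ such that
$$1-|c_t|^2\le C_0\,z(s,T)\quad\text{for }0\le t\le3T,\qquad z(s,T)\le C_0\,\mathbb E_t\operatorname{Var}_t.\tag{3.4}$$

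The first inequality holds because $1-\cos t(u-u')\le5\langle u-u'\rangle_T$. For the second, observe that
$$2\operatorname{Var}_t=\iint|\chi_T(u)e^{itu}-\chi_T(u')e^{itu'}|^2\,dK(u)\,dK(u').$$
It suffices to bound the average of the integrand below by a multiple of $\langle u-u'\rangle_T$. This average is at least
$$\max(|\chi_T(u)|,|\chi_T(u')|)^2\,\bigl(1-|m_T(u-u')|^2\bigr).$$
Since $|\chi_T|\ge1-|m_T|^2$, this is enough unless $T|u|$ and $T|u'|$ are both below a small absolute constant. In that range, the derivative of $u\mapsto\chi_T(u)e^{itu}$ stays within $T/4$ of $\chi_T'(0)$, and $|\chi_T'(0)|\ge T/2$. The bound follows again.

We also need a local form of transversality. For positive $a\in\mathcal Z$ and all $t\in G$,
$$\tau(a^2(1-\operatorname{Re}c_t))\le\tau(a^2(1-|c_t|^2))+3\|a\|_\infty\|\alpha_s(a)-a\|_2.\tag{3.5}$$
Indeed, $\tau(a^2|c_t|^2)\le\|\mathrm E_N(\alpha_s(\lambda_t)a)\|_2^2$. Replace $\alpha_s(\lambda_t)a$ by $\alpha_s(\lambda_ta)$, apply $(\mathrm E_N\alpha_s)^2\le\mathrm E_N\alpha_s$ to the vector $\lambda_ta$, and then undo the replacement.

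**Step 3: A gap for the deformation.** Put $\delta=1/(200C_0^3)$. Let $(T_n,\phi_n)$ be any subsequence of the data of Lemma 2.2, and let $s_n\to0$. Let $z\in\mathcal Z$ be the weak limit along $\omega$ of $z(s_n,T_n)$, and put $f=1_{[0,\delta]}(z)$. We prove that
$$zyf=0.\tag{3.6}$$

Put $\Gamma=\|z^{1/2}yf\|_2^2$. By (3.2), we have $\Gamma=\sum_j\tau(zy_jfy_j^*)$ for every $k$. Fix $k$. We drop the index $n$ from the objects of Step 2, and all limits are taken along $\omega$. For a family $v=(v_{j,t})$ of vectors, put $\|v\|_T^2=\mathbb E_t\sum_j\|v_{j,t}\|^2$. Plancherel's theorem gives
$$\|\phi_n\star v\|_T\le6\sup_{0\le t\le3T}\Bigl(\sum_j\|v_{j,t}\|^2\Bigr)^{1/2}.\tag{3.7}$$
We compare a linear and a quadratic quantity:
$$\mathrm{Lin}=\lim_n\bigl\|(h_ty_{j,t}+y_{j,t}h_t^*)f\bigr\|_T,\qquad\mathrm{Quad}=\lim_n\sup_{0\le t\le3T}\sum_j\|d_ty_jd_t^*f\|_2^2 .$$

**Claim 1.** $\mathrm{Lin}\le6\,\mathrm{Quad}^{1/2}+O(k^{-1/2})$.

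Put $g_t=w_t-1$. We have $\|\alpha_s(y_{j,t})-w_ty_{j,t}w_t^*\|_2=\|\alpha_s(y_j)-y_j\|_2\to0$. Hence, uniformly in $t$,
$$\alpha_s(y_{j,t})=y_{j,t}+g_ty_{j,t}+y_{j,t}g_t^*+d_ty_jd_t^*+o(1).\tag{3.8}$$
Apply $\phi_n\star$ to each term. Since $\chi_T(0)=0$, Lemma 2.2 with $u=0$ shows that the left side and the first term on the right tend to zero.

Consider $y_{j,t}g_t^*$. As a left $eM(U)e$-module, $\mathrm L^2(\widetilde N)$ embeds into a multiple of $e\mathrm L^2(M(U))$. There we have
$$y_{j,t}g_t^*=e\ell(U_t\xi_j)g_t^*+e\ell(U_t\overline\xi_j)^*g_t^* .$$
The squared norms of the second terms sum over $j$ to $O(1/k)$. By (3.7), we may discard them at a cost of $O(k^{-1/2})$. The first term is the image of $U_t\xi_j\otimes g_t^*$ under a fixed contraction.

Each of the families $\zeta_t=w_t^*$ and $\zeta_t=1$ satisfies $\langle\zeta_t,\zeta_{t'}\rangle=\int e^{i(t-t')u}d\rho(u)$ for a probability measure $\rho$. If $\mu_j$ is the spectral measure of $\xi_j$, then
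$$\bigl\|(\phi_n\star(U\xi_j\otimes\zeta))_t-U_t\xi_j\otimes(\chi_T\star\zeta)_t\bigr\|^2=\iint|\phi_n(\gamma+u)-\chi_T(u)|^2\,d\mu_j(\gamma)\,d\rho(u).$$
This tends to zero by Lemma 2.2. Moreover $\chi_T\star g^*=h^*$. Restoring the annihilation terms, we find that $\phi_n\star$ sends $(y_{j,t}g_t^*)$ to $(y_{j,t}h_t^*)$, up to $O(k^{-1/2})+o(1)$ in $\|\cdot\|_T$.

The same argument applies to the vectors $\overline\xi_j$. The measures involved are real, so we may take adjoints. Thus $\phi_n\star$ sends $(g_ty_{j,t})$ to $(h_ty_{j,t})$ with the same error. Multiply (3.8) by $f$ on the right and use (3.7) for the last two terms. This proves the claim.

For the next two claims, note that $\lambda_t$ and $\alpha_{s_n}(\lambda_t)$ asymptotically commute with every element of $\mathcal C$, uniformly in $t$. If $a=(a_n)\in\mathcal C'\cap\widetilde N^\omega$, then $\mathrm E(a)\in\mathcal Z$, so $\mathrm E(a)$ is the weak limit of $\mathrm E_{\mathcal Z}(a_n)$. Also, an estimate that holds in the limit for every choice of $(t_n)$ holds uniformly in $t$.

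**Claim 2.** $\mathrm{Quad}\le4C_0^2\,\delta\,\Gamma+O(k^{-1/2})$.

Let $0\le t_n\le3T_n$, and put $d=(d_{t_n})$ and $a=d^*d$ in $\mathcal C'\cap\widetilde N^\omega$. We have $\mathrm E_{\mathcal Z}(d_t^*d_t)=2-2\operatorname{Re}c_t$. So (3.4) and (3.5) give $\mathrm E(a)\le2C_0z$, and hence $\mathrm E(af)\le2C_0\delta f$. Since $d$ commutes with $f$, (3.3) yields
$$\sum_j\|dy_jd^*f\|_2^2=\sum_j\langle ay_j,y_jaf\rangle\le4C_0^2\,\delta\,\Gamma+O(k^{-1/2}).$$

**Claim 3.** $\mathrm{Lin}^2\ge\Gamma/C_0-O(k^{-1/2})$.

Let $0\le t_n<T_n$. Put $a=(\lambda_{t_n}^*h_{t_n}\lambda_{t_n})\in\mathcal C'\cap\widetilde N^\omega$ and $a^\circ=a-\mathrm E(a)$. Project onto the orthogonal complement of $N$, and estimate the cross term by (3.3). This gives
$$\sum_j\|(ay_j+y_ja^*)f\|_2^2\ge\sum_j\|(a^\circ y_j+y_ja^{\circ*})f\|_2^2\ge\sum_j\tau\bigl(\mathrm E(a^{\circ*}a^\circ)\,y_jfy_j^*\bigr)-O(k^{-1/2}).$$
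The left side equals $\lim_n\sum_j\|(h_{t_n}y_{j,t_n}+y_{j,t_n}h_{t_n}^*)f\|_2^2$. On the right, $\mathrm E(a^{\circ*}a^\circ)=\mathrm E(a^*a)-|\mathrm E(a)|^2$ dominates the weak limit of $\operatorname{Var}_{t_n}$. The resulting inequality is uniform in $t$. Averaging it over $t$ and using (3.4) proves the claim.

Combine the three claims and let $k\to\infty$. We obtain $\Gamma\le144\,C_0^3\,\delta\,\Gamma$. So $\Gamma=0$, which is (3.6).

**Step 4: A continuity argument.** Let $q$ be a minimal projection of $\mathcal C_0$, and let $0<\varepsilon<\delta\tau(q)$. We claim that there are $s_0>0$ and $n_0$ such that $\tau(q\,z(s,T_n))\ne\varepsilon$ for all $s\le s_0$ and $n\ge n_0$.

Otherwise Step 3 applies with $\tau(qz)=\varepsilon$. By (3.6) we have $(1-f)yf=0$, so $f\in\mathcal C_0$. As $f$ commutes with $q$, the projection $fq$ is $0$ or $q$. The first case would give $\tau(qz)\ge\delta\tau(q)>\varepsilon$. In the second case $zqy=zyfq=0$, so $zq=0$ by (3.1). Both are impossible, and the claim follows.

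The function $s\mapsto\tau(q\,z(s,T_n))$ is continuous and vanishes at $0$. It therefore stays below $\varepsilon$ for $s\le s_0$ and $n\ge n_0$. For fixed $s$, the element $z(s,T_n)$ converges pointwise to $(K\times K)\{u\ne u'\}$, which dominates $(1-|c_t|^2)/2$ for every $t$. Hence
$$\sup_t\tau\bigl(q(1-|c_t|^2)\bigr)\le2\varepsilon\quad\text{for all }s\le s_0 .$$
Since $\mathcal C_0$ is atomic, $\sup_t\tau(1-|c_t|^2)\to0$ as $s\to0$. Finally, (3.5) with $a=1$ gives $\|d_t\|_2^2\le2\tau(1-|c_t|^2)$. ∎

### 3.2. From uniform convergence to conjugacy

We prove Theorem A together with the following complement.

**Proposition 3.2.** *If $\theta$ maps onto a corner, then $V$ is weakly mixing, and $v$ can be chosen with $vv^*\in\mathrm L(G')\otimes e_{11}$ and $v\theta(\mathrm L(G))v^*=\mathrm L(G')vv^*$.*

*Proof of Theorem A and Proposition 3.2.* Identify $M(U)$ with its image, put $B=\mathrm L(G)$, and use the notation of Subsection 2.4. Take $e$ as in Subsection 3.1. We first show that $Bq\preceq A$ for every nonzero projection $q\in B'\cap eM^\infty e$.

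Since $M$ is a factor, $e$ is equivalent to a projection in $A\,\overline\otimes\,\ell^\infty$. So for this purpose we may assume that $\alpha_s(e)=e$. Put $N=eM^\infty e$ and $\widetilde N=e\widetilde M^\infty e$.

The bimodule $\mathrm L^2(\widetilde N^\omega)\ominus\mathrm L^2(N^\omega)$ lies in an ultrapower of $\mathrm L^2(\widetilde N)\ominus\mathrm L^2(N)$, so it is weakly coarse. The bimodule $\mathrm L^2(N^\omega)\ominus\mathrm L^2(N)$ is weakly coarse by Proposition 2.3. We apply that proposition to $V$ if $V$ is mixing, and to $U$ if $\theta$ maps onto a corner. Theorem 3.1 and Lemma 2.4, for the group $\{\lambda_tq\}$, now give $Bq\preceq A$.

We obtain a projection $f\in A$ of finite trace, a normal unital homomorphism $\vartheta:B\to Af$, and a nonzero partial isometry $v_0\in qM^\infty f$ with $bv_0=v_0\vartheta(b)$. The projection $v_0^*v_0$ lies in $R=\vartheta(B)'\cap fMf$.

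*Assume that $V$ is mixing.* The map $\vartheta$ is composition with a Borel map whose level sets are null. Lemma 2.1, applied to $\nu_V$, gives $R=Af$. Thus $v_0^*Bv_0\subset A$. The projections $e$ increase to the unit of $M(U)$. So a maximal family $(v_i)$ of such partial isometries with orthogonal ranges satisfies $\sum_iv_iv_i^*=\theta(1)$. Take $v=\sum_ie_{i1}v_i^*$.

*Assume that $\theta$ maps onto a corner.* We argue as in [Po06a, Theorem A.1]. Since $B$ is maximal abelian in that corner, we have $v_0^*v_0Rv_0^*v_0=\vartheta(B)v_0^*v_0$. Let $z$ be the central support of $v_0^*v_0$ in $R$. Then $Rz$ is finite of type I, with centre $\vartheta(B)z\subset Az$.

Write $M=P\rtimes G'$. The algebra $Rz$ contains $(A'\cap M)z=(P^{G'}\overline\otimes A)z$, and $z$ is central in $A'\cap M$. So a nonzero direct summand of $P^{G'}\overline\otimes A$ has finite dimension as an $A$-module. In particular, $P^{G'}$ is not diffuse.

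If $V$ had an eigenvector $\eta$, which we take with $\eta=\overline\eta$ when its eigenvalues are real, then one of the invariant elements $W(\eta)^*W(\eta)$ and $W(\eta)W(\eta)^*$ would have an atomless free Poisson law [Sh97, Section 4]. Then $P^{G'}$ would be diffuse. Hence $V$ is weakly mixing and $A$ is maximal abelian.

Every projection of the finite algebra $R$ is equivalent to one in its maximal abelian subalgebra $Af$. So we may assume that $v_0^*v_0\in A$, and then $v_0^*Bv_0=Av_0^*v_0$. Take a maximal family $(v_i)$ as before. For $i\ne j$, singularity of $B$ gives $v_iv_j^*\in B$, and hence $v_iv_j^*=0$. Take $v=\sum_iv_i^*$. ∎

## 4. Proof of Theorem B

### 4.1. Generic Rajchman measures

Rudin [Ru60] constructed Rajchman measures on independent sets. We use the combination of random sampling and Baire category that is customary in this subject; see for instance [Kö07].

**Proposition 4.1.** *Every $\mu$ in a dense $G_\delta$ subset of $\mathcal P$ is concentrated on a Borel set $S$ that is algebraically independent over $\mathbb Q$, and all its representations $U_E$ are lacunary.*

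*Proof.* For $n>10$, let $\mathcal P_n$ be the set of $\mu\in\mathcal P$ for which there are $0<r<n^{-2}$ and a finite set $D\subset(0,1)$ with the following properties.

- (a) We have $\mu(D+(-r,r))>1-2^{-n}$, and $\mu([a-r,a+r])<1/n$ for all $a\in D$.
- (b) Let $p$ be a nonzero integer polynomial whose number of variables, degree and coefficients are bounded by $n$. Then $p$ does not vanish when its arguments lie within distance $nr$ of distinct points of $D$.

Convergence in $\mathcal P$ implies weak convergence, so $\mathcal P_n$ is open.

Measures $\nu$ with a smooth density supported in $(0,1)$ are dense in $\mathcal P$. Given such a $\nu$, let $D$ consist of $N$ independent samples from $\nu$, and put $r=e^{-\sqrt N}$. Let $\mu_N$ be the empirical measure convolved with the uniform law on $(-r,r)$.

For a nonzero polynomial $p$ on a cube, the set $\{|p|\le\varepsilon\}$ has measure $O(\varepsilon^c)$ for some $c>0$. So (b) fails with probability $O(N^nr^c)\to0$. Moreover, (b) implies (a) for $\mu_N$ when $N>n$.

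Apply Hoeffding's inequality on a $1/N$-net of $[-r^{-2},r^{-2}]$. It shows that, in probability, the Fourier transform of the empirical measure is uniformly close to $\widehat\nu$ on that interval. Outside it, the factor $\sin(rt)/(rt)$ is at most $r$ in modulus. Since $\widehat\nu$ vanishes at infinity, $\mu_N\to\nu$ in probability in $\mathcal P$. Thus $\mathcal P_n$ is dense.

Let $\mu\in\bigcap_n\mathcal P_n$, with data $(D_n,r_n)$. The set $S=\liminf_n(D_n+(-r_n,r_n))$ is conull by (a) and algebraically independent by (b).

Put $S_n=D_n\cup-D_n$ and $R_n=nr_n/10$. By (b), a signed sum of at most four points of $D_n$ is either formally zero or at distance at least $10R_n$ from $0$ in $\widehat G$. So $S_n$ is $3R_n$-separated. Moreover, for $|u|\ge2R_n$, at most two pairs $(a,a')\in S_n^2$ satisfy $|a+u-a'|\le R_n+r_n$. Together with (a), this proves lacunarity. ∎

Fix such $\mu$ and $S$. After removing finitely many points from $S$, we may assume that $S\cup\{\pi\}$ is linearly independent over $\mathbb Q$.

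### 4.2. Isomorphisms

*Proof of Theorem B(1).* Put $U=U_E$. Its spectral measure $\widetilde\mu$ is the sum of $\mu|_E$ and its reflection. By independence, the measures $\widetilde\mu^{*k}$ are mutually singular, and $n_U=k!$ almost everywhere for $\widetilde\mu^{*k}$.

By Proposition 3.2, the representation $V$ is weakly mixing, and there is an isomorphism $M(U)\to1_YM(V)1_Y$ that maps $\mathrm L(G)$ onto $\mathrm L^\infty(Y)$, for some $Y\subset\widehat G$. It induces a nonsingular isomorphism $\Delta:\widehat G\to Y$ that scales the trace by a constant. Put
$$d(x,\gamma)=\Delta(x+\gamma)-\Delta(x).$$
By Subsection 2.1, the map $\Delta\times\Delta$ carries $[\nu_U]$ onto the restriction of $[\nu_V]$ to $Y\times Y$. Moreover, $n_V(d(x,\gamma))=n_U(\gamma)$ almost everywhere.

Let $\mu'$ be the restriction of $\nu_V$ to $\{n_V=1\}$. Since $V$ has atomless spectrum, the flip shows that $V^{\otimes k}$ has even or infinite multiplicity for $k\ge2$. Hence $\mathrm L^2(\mu')$ is contained in $V$, and $\mathrm L^2(\mu'\times\mu')$ is contained in $V^{\otimes2}$.

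Disintegrate $\mu'\times\mu'$ along the sum map. Over $\{n_V=2\}$, the conditional measures are flip invariant, avoid the diagonal and have at most two points. So there is a conull set $Z\subset\widehat G^2$ with the following property: two points of $Z$ whose common sum lies in $\{n_V=2\}$ agree up to order.

Let $(x,\gamma,\gamma')$ be distributed according to $dx\,d\widetilde\mu\,d\widetilde\mu$. For almost every $x$, the image of $\widetilde\mu$ under $d(x,\cdot)$ is absolutely continuous with respect to $\mu'$. By Fubini's theorem, the pairs
$$\bigl(d(x,\gamma),\,d(x+\gamma,\gamma')\bigr)\quad\text{and}\quad\bigl(d(x,\gamma'),\,d(x+\gamma',\gamma)\bigr)$$
therefore lie in $Z$ almost everywhere. Their common sum $d(x,\gamma+\gamma')$ lies in $\{n_V=2\}$. Their first entries differ, because $\Delta$ is injective. Hence $d(x+\gamma',\gamma)=d(x,\gamma)$ almost everywhere.

A closed subgroup of $\widehat G$ of full $\widetilde\mu$-measure equals $\widehat G$. So $d(\cdot,\gamma)$ is essentially constant for $\widetilde\mu$-almost every $\gamma$. The $\gamma$ with this property also form a closed subgroup. Thus $\Delta$ is a continuous endomorphism of $\widehat G$ plus a constant.

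For $G=\mathbb Z$, injectivity gives $\Delta(x)=\pm x+a$. For $G=\mathbb R$, the scaling of $e^{-x}dx$ gives $\Delta(x)=x+a$. In both cases $Y=\widehat G$, which proves the statement on the fundamental group, and
$$\bigoplus_{k\ge1}U^{\otimes k}\cong\bigoplus_{k\ge1}V^{\otimes k}.$$

In particular, the spectral measure of $V$ is absolutely continuous with respect to $\nu_U$. So $V^{\otimes k}$ is disjoint from $U$ for $k\ge2$, and hence $V\cong U\oplus U'$. Since $n_U$ is finite almost everywhere, $U'=0$. ∎

### 4.3. Embeddings

An embedding induces maps between the spectra that are only partially defined and need not be injective. We replace the parallelograms of the last proof by hexagons.

**Lemma 4.2.** *Let $S\subset\mathbb R$ be a Borel set that is linearly independent over $\mathbb Q$, and let $\sigma$ be a Rajchman measure on $\mathbb R$. Let $\Delta,\Delta':\mathbb R\to\mathbb R$ be Borel maps with null level sets. Assume that*
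$$c(x,\gamma)=\Delta(x+\gamma)-\Delta'(x)$$
*belongs to $S$ on a set $\Sigma$ of positive measure for $dx\,d\sigma(\gamma)$. Then there are $\kappa\ne0$ and $\kappa_0$ such that $\sigma\{\gamma:\kappa\gamma+\kappa_0\in S\}>0$.*

*Proof.* **Step 1: The functions $c(\cdot,\gamma)$ have atoms.** Choose an interval $I$ and a non-null set $\Lambda_0$, of diameter much smaller than $|I|$, such that $\Sigma$ fills more than $99\%$ of $I\times\Lambda_0$. For a positive measure set of $(x,\gamma_1,\gamma_2,\gamma_3)$, all six numbers $c_{ij}=c(x+\gamma_i,\gamma_j)$ with $i\ne j$ then lie in $S$. They satisfy
$$c_{12}+c_{23}+c_{31}=c_{21}+c_{32}+c_{13}.$$
By independence, $c_{12}$ equals $c_{21}$, $c_{13}$ or $c_{32}$. The first case says that $\Delta'(x+\gamma_1)=\Delta'(x+\gamma_2)$. The second says that $\Delta(x+\gamma_1+\gamma_2)=\Delta(x+\gamma_1+\gamma_3)$. Both are null events by Lemma 2.1.

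Hence $c(x+\gamma_1,\gamma_2)=c(x+\gamma_3,\gamma_2)\in S$ with positive measure. Apply Lemma 2.1 again, for fixed $\gamma_2$ and $\gamma_3$. For $\gamma$ in a non-null set $\Lambda$, the function $c(\cdot,\gamma)$ takes a value $c(\gamma)\in S$ on a bounded set $X_\gamma$ of positive measure. We choose these data measurably in $\gamma$.

**Step 2: The map $c$ is locally affine.** Put $\eta=10^{-3}$. The measure algebra is separable. So after shrinking $\Lambda$, there is a set $X$ such that, for all $\gamma,\gamma'\in\Lambda$,
$$|X_\gamma\triangle X|<\eta|X|\quad\text{and}\quad|(X+\gamma-\gamma')\triangle X|<\eta|X| .$$

Call $u$ *$\varepsilon$-good with value $d(u)$* if $\Delta'(x+u)-\Delta'(x)=d(u)$ on a subset of $X\cap(X-u)$ of measure at least $(1-\varepsilon)|X|$. For $\gamma,\gamma'\in\Lambda$, the difference $\gamma-\gamma'$ is $3\eta$-good with value $c(\gamma)-c(\gamma')$.

For $a\in\mathbb R$, let $p_a$ be the spectral measure, under translations, of the unit vector $|X|^{-1/2}e^{ia\Delta'}1_X\in\mathrm L^2(\mathbb R)$. We have $|\widehat p_a(\gamma-\gamma')|\ge1-6\eta$ for $\gamma,\gamma'\in\Lambda$. Let $\sigma_\Lambda$ be the normalised restriction of $\sigma$ to $\Lambda$. Squaring and averaging gives
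$$\iint|\widehat\sigma_\Lambda(t-t')|^2\,dp_a(t)\,dp_a(t')\ge1-12\eta .$$

The measure $\sigma_\Lambda$ is Rajchman, so there is $L$ with $|\widehat\sigma_\Lambda|^2\le1/2$ outside $[-L,L]$. Then $(p_a\times p_a)\{|t-t'|>L\}\le24\eta$. Hence $|\widehat p_a(u)|^2\ge1-49\eta$ for all $a$ and all $|u|\le\sqrt\eta/L$. Wiener's theorem in the variable $a$ shows that every such $u$ is $49\eta$-good.

The function $d$ is measurable. It is additive near $0$, because the three sets involved in $d(u+u')=d(u)+d(u')$ intersect. So $d(u)=\kappa u$ near $0$. We have $\kappa\ne0$, since $\Delta'$ has null level sets. Finally, $c(\gamma)-\kappa\gamma$ is constant on a non-null subset of $\Lambda$ of small diameter. ∎

*Proof of Theorem B(2).* If $\mu(E\setminus F)=0$, then $M(U_E)\subset M(U_F)$. Conversely, suppose that there is a stable embedding $\theta$ and that $\mu(E\setminus F)>0$. Restricting $\theta$, we may assume that $E$ and $F$ are disjoint subsets of $S$.

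Put $M=M(U_F)$ and $A=\mathrm L(G)\subset M$. By Theorem A, we may assume that
$$\theta(b)=\sum_i(b\circ\Delta_i)1_{Y_i}\otimes e_{ii}\qquad(b\in\mathrm L(G)),$$
where the maps $\Delta_i:Y_i\to\widehat G$ have null level sets.

A $\mathrm{II}_1$ factor does not embed into a finite type I algebra, so the image of $\theta$ is not contained in $A^\infty$. Hence some matrix entry $\theta(W(\xi))_{ij}$ lies outside $A$. Subtract its expectation onto $A$ and cut by a large finite projection of $A$. This gives a nonzero vector $\zeta(\xi)\in\mathrm L^2(M)\ominus\mathrm L^2(A)$.

The map $\xi\mapsto\zeta(\xi)$ is bounded and linear. It intertwines $U_E(t)$ with multiplication by $\exp\bigl(it(\Delta_i(x+\gamma)-\Delta_j(x))\bigr)$. Therefore $\Delta_i(x+\gamma)-\Delta_j(x)\in\pm E$ on a set of positive measure for $dx\,d\sigma(\gamma)$, where $\sigma$ is some convolution power of the symmetrisation of $\mu|_F$.

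If $G=\mathbb Z$, lift all these data to $\mathbb R$. Extend the two maps by the identity outside their domains. After changing their signs and adding a constant if needed, Lemma 4.2 applies to the set $E$.

Since $\sigma$ is atomless, we obtain three distinct signed sums $\gamma_1,\gamma_2,\gamma_3$ of elements of $F$ such that the numbers $a_l=\kappa\gamma_l+\kappa_0$ are distinct elements of $E$. Then
$$(a_1-a_2)(\gamma_1-\gamma_3)=(a_1-a_3)(\gamma_1-\gamma_2),$$
which contradicts the algebraic independence of $S$. ∎

## 5. Proof of Theorem C

We use two published results. Let $Q\subset M$ be an inclusion with separable preduals and faithful normal expectation $\mathrm E_Q$, and let $\varphi=\varphi\circ\mathrm E_Q$ be a faithful normal state.

- **(F1)** There is a projection $q$, central in both $Q'\cap M$ and $Q'\cap M^\omega$, such that $(Q'\cap M^\omega)q=(Q'\cap M)q$ is atomic and $(Q'\cap(M^\omega)^{\varphi^\omega})(1-q)$ is diffuse [HR15, Theorem 2.3].
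- **(F2)** If $Q'\cap Q^\omega$ is diffuse, there is a decreasing sequence of diffuse abelian subalgebras $A_n\subset Q$ with expectation such that $Q=\bigvee_n(A_n'\cap Q)$. This result of Houdayer and Raum is [HU16, Theorem 3.1].

Recall also that an algebra containing a diffuse subalgebra with expectation is diffuse. Corners of a solid algebra are solid, as one sees by replacing $Q_0\subset pMp$ with $Q_0\oplus\mathbb C(1-p)$.

*Proof of Theorem C.* Let $M$ be solid, and let $Q\subset M$ and $\varphi$ be as above, with $Q'\cap M^\omega$ diffuse. By (F1), the algebra $D=Q'\cap(M^\omega)^{\varphi^\omega}$ is diffuse. The algebra $D'\cap M$ contains $Q$, is invariant under the modular group and gives rise to the same $D$. It suffices to prove that it is amenable. So we assume that $Q=D'\cap M$.

View $\mathrm L^2(Q)$ inside $\mathrm L^2(M)$. Take a dense sequence $(\xi_i)_{i\ge1}$ in its unit ball with $\xi_1=\varphi^{1/2}$, and put
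$$\delta(x)=\sum_i2^{-i}\|x\xi_i-\xi_ix\|\qquad(x\in M).$$
Then $D$ consists of the classes of bounded sequences with $\lim_\omega\delta(x_n)=0$; see [AH14, Section 4].

**Step 1: The centre of $D$ lies in $Q^\omega$.** Let $\mathrm E_\omega:M^\omega\to M$ be the canonical expectation. For $u\in\mathcal U(D)$, the map $\Theta_u(x)=\mathrm E_\omega(uxu^*)$ is normal on $M$ and contracts $\|\cdot\|_\varphi$. Since $\delta$ is subadditive on products of unitaries, a diagonal argument shows that each $\Theta_u\Theta_v(x)$ has the form $\Theta_w(x)$.

The weakly closed convex hull of $\{\Theta_u(x):u\in\mathcal U(D)\}$ is therefore invariant under all $\Theta_u$. Its element $x_0$ of minimal $\|\cdot\|_\varphi$ is fixed by them. As $\|ux_0u^*\|_{\varphi^\omega}=\|x_0\|_\varphi$, this forces $x_0\in D'\cap M=Q$. Hence
$$\|x-\mathrm E_Q(x)\|_\varphi\le\sup_{u\in\mathcal U(D)}\|uxu^*-x\|_{\varphi^\omega}.$$

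Let $z=(z_n)\in\mathcal Z(D)$. For $x=z_n$, the right side tends to zero along $\omega$. Otherwise we could pick unitaries $u_n\in M$ with $\delta(u_n)\le1/n$ such that $(u_n)\in D$ does not commute with $z$. Thus $z\in Q'\cap Q^\omega$.

**Step 2: Reduction to the case where $D$ is a factor.** Apply (F1) to the inclusion $Q\subset Q$. We get $q\in\mathcal Z(Q)$ such that $(Q'\cap Q^\omega)(1-q)$ is diffuse and $(Q'\cap Q^\omega)q=\mathcal Z(Q)q$ is atomic. By (F2) and solidity, $Q(1-q)$ is generated by an increasing sequence of amenable subalgebras. So it is amenable.

Let $p$ be a minimal projection of $\mathcal Z(Q)q$. Then $p\in\mathcal Z(D)$, and $Dp$ is a $\mathrm{II}_1$ factor by Step 1. It remains to show that $Qp$ is amenable. Cutting by $p$, we assume that $D$ is a $\mathrm{II}_1$ factor.

**Step 3: Moving $Q$.** For every $\varepsilon>0$ there is $\eta>0$ with the following property. Let $a,b\in M$ be self-adjoint contractions with $\delta(a),\delta(b)\le\eta$, whose laws under $\varphi$ are within Lévy distance $\eta$ of Lebesgue measure on $[0,1]$. Then some $u\in\mathcal U(M)$ satisfies $\delta(u)\le\varepsilon$ and $\|ubu^*-a\|_\varphi\le\varepsilon$. Otherwise, the $\mathrm{II}_1$ factor $D$ would contain two self-adjoint elements with the same law that are not approximately unitarily equivalent.

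Since $D$ is diffuse, we can therefore find self-adjoint contractions $a_j$ and unitaries $u_j$ in $M$ such that $\delta(a_j)\to0$, the laws of $a_j$ converge to Lebesgue measure on $[0,1]$, and
$$\delta(u_j)\le2^{-j},\qquad\|u_ja_{j+1}u_j^*-a_j\|_\varphi\le2^{-j}.$$
Put $v_j=u_1\cdots u_j$. The sequences $v_j\xi v_j^*$, for $\xi\in\mathrm L^2(Q)$, and $v_ja_{j+1}\varphi^{1/2}v_j^*$ are Cauchy in $\mathrm L^2(M)$.

Let $\zeta=\lim_jv_j\varphi^{1/2}v_j^*$. Denote by $\psi$ its vector state and by $s$ the support of $\psi$. All the above limits lie in $s\mathrm L^2(M)$. This is clear for $\xi\in\varphi^{1/2}Q$, and it follows in the other cases from density and from $\delta(a_j)\to0$.

Since $M'\zeta$ is dense in $s\mathrm L^2(M)$, the strong limits
$$\theta(x)=\lim_jv_jxv_j^*s\quad(x\in Q),\qquad a=\lim_jv_ja_{j+1}v_j^*s$$
exist and belong to $sMs$. It follows that $\theta:Q\to sMs$ is a unital $*$-homomorphism with $\psi\circ\theta=\varphi$. In particular, $\theta$ is normal and injective. The element $a$ is self-adjoint, commutes with $\theta(Q)$, satisfies $a\zeta=\zeta a$, and has Lebesgue law under $\psi$. Hence $\theta(Q)'\cap sMs$ is diffuse.

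Finally, let $\Phi(x)$ be the weak limit along $\omega$ of $\mathrm E_Q(v_j^*xv_j)$. Then $\Phi:M\to Q$ is unital and completely positive, with $\varphi\circ\Phi=\psi$ and $\Phi\circ\theta=\mathrm{id}$. So $\theta\circ\Phi$ is a faithful normal expectation from $sMs$ onto $\theta(Q)$. By solidity, $Q\cong\theta(Q)$ is amenable. ∎
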